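\documentclass[11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\BO}{\textsc{BlindOracle}}
\newcommand{\BP}{\textsc{BlindPrice}}

\title{Constant Advice Suffices for Online $k$-Server}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Emek, Fraigniaud, Korman, and Ros\'en (ICALP 2009) study the $k$-server problem when each request comes with $b$ bits of advice. Work of B\"ockenhauer et al.\ and of Renault and Ros\'en gives a competitive ratio of $O(\lceil(\log k)/b\rceil)$ on general metric spaces, leaving open whether constant advice can give a constant ratio. We show that it can. As in Wei's approach to caching with predictions, we attach one number to each request and let the algorithm follow these numbers blindly. Our numbers are prices computed by an auction, and only their low-order bits need to be sent. The resulting deterministic algorithm is $(1+O(2^{-b/4}))$-competitive on every metric space, for every $k$ and every $b\ge1$. In the advice-tape model, we also determine the amortized advice needed for ratio $1+\eps$ up to an additive constant: it is $\log_2\min\{k,1/\eps\}\pm O(1)$ bits per request.
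\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An online algorithm loses to the offline optimum because it lacks information about the future. \emph{Advice complexity} measures how much information is missing \cite{DKP09,BKKKM09,EFKR11}: an oracle that sees the whole input sends bits to the algorithm, and one asks for the best competitive ratio attainable with a given number of bits. The same question arises for algorithms with machine-learned predictions \cite{LV18}, where it asks how much a predictor has to say in order to be useful.

This paper concerns the \emph{$k$-server problem} \cite{MMS90}. There are $k$ servers in a metric space, requests arrive at points of the space, and some server must be moved to each request. The objective is the total distance traveled. Online caching is the special case of a uniform metric, and there one bit of advice per request is enough to be optimal \cite{DKP09}. On a general metric, $\lceil\log k\rceil$ bits per request are enough, since the oracle can name the server to move. (All logarithms are base $2$.)

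Shorter advice for general metrics was first considered by Emek, Fraigniaud, Korman, and Ros\'en \cite{EFKR11}. With $b$ bits per request, for $b$ between a fixed constant and $\log k$, they obtain a competitive ratio of
\[ k^{O(1/b)}. \]
B\"ockenhauer, Komm, Kr\'alovi\v{c}, and Kr\'alovi\v{c} \cite{BKKK17} improve this to $O((\log k)/b)$ in a model where the advice is read from a tape. They also show that exact optimality takes $\Omega(\log k)$ bits per request. Renault and Ros\'en \cite{RR15} achieve
\[ \left\lceil\frac{\lceil\log k\rceil}{b-2}\right\rceil \]
with $b\ge3$ bits delivered alongside each request. This is the best bound for general metrics that we know of, and it is constant only when $b=\Omega(\log k)$. The question left by this line of work is whether a constant number of bits per request can give a ratio independent of $k$.

\subsection{Our Contribution}

We answer this question affirmatively. One bit per request gives a constant ratio, and $O(\log(1/\eps))$ bits give ratio $1+\eps$.

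Our approach resembles Wei's treatment of caching with predictions \cite{Wei20}. His algorithm \BO{} receives one number with each request and trusts these numbers completely. Its loss is bounded by comparing it with the optimum through a matching, and robustness is left to a black-box combiner. We follow him in using a combiner, but work on arbitrary metrics. The number attached to a request is now a \emph{price} for the server that the request leaves behind. Our algorithm, \BP{}, moves the server that minimizes distance plus price.

Two facts make this rule work. First, for any step size $\eta$ there are prices, all multiples of $\eta$, under which \BP{} loses at most $\eta$ per request. The usual dual prices do not suffice, because the algorithm would need further advice to break ties. We run an auction that favors earlier requests, so that the online run breaks every tie correctly by itself. Second, the triangle inequality forces nearby servers to have similar prices. The algorithm therefore needs each price only modulo a small number, and this is why $k$ disappears from the bound.

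Our main result is for the tape model, with $n$ denoting the number of requests. (Section~\ref{sec:setup} defines both advice models.)

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ there is a deterministic $k$-server algorithm that is strictly $(1+\eps)$-competitive on every metric space and reads at most
\[ n\log\min\{k,1/\eps\}+O(n+k) \]
bits of advice.
\end{theorem}

Any positive rate of advice, however small, still gives a ratio independent of $k$:

\begin{theorem}\label{thm:sparse}
For every integer $H\ge2$ there is a deterministic $k$-server algorithm that is strictly $31H$-competitive on every metric space and reads $O((n/H+k)\log H)$ bits of advice.
\end{theorem}

A positive rate is necessary: Mikkelsen \cite{Mik16} shows that with $o(n)$ bits the ratio is $\Omega(\log k)$ already for caching. We do not claim that the dependence on $H$ is optimal, and we have not optimized constants. The constructions behind the two theorems extend to the per-request model and to advice that may be wrong:

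\begin{corollary}\label{cor:request}
For every $b\ge1$ there is a deterministic $k$-server algorithm that receives $b$ bits with each request and is $(1+O(2^{-b/4}))$-competitive on every metric space. The hidden constant is absolute, and the additive term depends only on the initial configuration.
\end{corollary}

\begin{corollary}\label{cor:robust}
Suppose that a finite metric space admits a $\rho$-competitive randomized $k$-server algorithm without advice, and let $\eps\in(0,1/2]$. Then it admits a randomized algorithm that receives $O(\log(1/\eps))$ bits with each request, is $(1+\eps)$-competitive when the bits come from the oracle, and is $(1+\eps)\rho$-competitive when they are arbitrary.
\end{corollary}

Finally, Theorem~\ref{thm:main} is tight up to an additive constant per request:

\begin{theorem}\label{thm:lower}
For every $k$ and $\eps\in(0,1]$ there is a countable metric space of diameter at most $2$ on which the following holds. For infinitely many $n$, a deterministic $(1+\eps)$-competitive algorithm must read at least
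\[ n\bigl(\log\min\{k,1/\eps\}-11\bigr) \]
bits of advice on some input of length $n$.
\end{theorem}

\subsection{Related Work}

Better bounds than that of \cite{RR15} were known for special metrics, including the Euclidean plane \cite{BKKK17}, trees \cite{RR15}, and sparse graphs \cite{GKL16}. Boyar et al.\ \cite{BFKLM17} survey the area. On the learning-augmented side, Antoniadis et al.\ study caching with one-bit predictions \cite{ABE23}, as well as metrical task systems with predictions of entire states \cite{ACEPS20}.

The closest precedent in spirit is the work of D\"urr, Konrad, and Renault \cite{DKR16} on unweighted online bipartite matching. They obtain a $(1-\eps)$-approximation with linear advice, prove a lower bound of order $\log(1/\eps)$ bits per vertex, and study advice that sorts vertices into priority classes. Their setting allows some vertices to stay unmatched, whereas we must serve every request.

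Several of our tools are classical. The auction in Section~\ref{sec:first} is a version of the ascending auctions of \cite{CK81,DGS86,Ber88}, and its cost bound is Bertsekas's approximate complementary slackness. Posted prices were used to steer $k$-server algorithms, without advice, by Cohen, Eden, Fiat, and Je\.z \cite{CEFJ15}. Saving advice by sending a server to a request and back is an idea from \cite{BKKK17,RR15}. Our lower bound repeats the nested-set gadget of \cite{BKKK17}, with a count that tolerates mistakes.

\subsection{Recent Developments}

A recent preprint \cite{Ope26} gives a randomized $O(\log^2k)$-competitive algorithm for every metric space, matching the lower bound of Bubeck, Coester, and Rabani \cite{BCR23}. It can serve as the fallback algorithm in Corollary~\ref{cor:robust}, but none of our proofs depend on it. Coester, Tudose, and Turoczy \cite{CTT26} study online minimization with predictions of dual solutions. Our prices are approximate dual variables, and our concern is the number of bits they take.

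\section{Preliminaries}

\subsection{Setup and Notation}\label{sec:setup}

Fix a metric space with distance $d$. A \emph{configuration} is a multiset of $k$ points, and $\dist(C,C')$ is the least cost of moving the servers from $C$ to $C'$. An algorithm is \emph{$c$-competitive} if $\ALG\le c\cdot\OPT+\beta$ on every request sequence, where $\beta$ does not depend on the sequence. It is \emph{strictly} $c$-competitive if $\beta=0$. For randomized algorithms, $\ALG$ is the expected cost against an oblivious adversary.

A schedule is \emph{lazy} if, for each request, it moves one server straight to the request and moves nothing else. Postponing moves makes any schedule lazy. This can be done online, does not increase the cost, and does not change which server handles which request. To serve a request by an \emph{excursion} is to move a nearest server there and then move it back.

In the \emph{tape model}, the oracle sees the input and writes a bit string, which the algorithm reads from left to right as it wishes. In the \emph{per-request model}, $b$ bits arrive with each request, before it is served. In neither model is the algorithm told $n$.

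\subsubsection{Matching instances}

A \emph{matching instance} is a finite sequence of arrivals, each a \emph{source} or a \emph{request} located at a point of the space. A \emph{solution} assigns to every request a distinct source that arrived before it, and its cost is the sum of the distances between assigned pairs. We number the requests $1,\ldots,L$ in order of arrival and write $d(t,u)$ for the distance between request $t$ and source $u$.

A $k$-server input gives a matching instance: the $k$ initial positions arrive first as sources, and each request is followed by a source at the same point. Solutions of this instance correspond to lazy schedules of the same cost. The $k$ sources that a solution leaves unused form the final configuration.

\subsubsection{BlindPrice}

Suppose that each source $u$ carries an integer price $p_u$, and fix a step size $\eta>0$. Call a source \emph{free} if it has arrived and has not been used. \BP{} assigns request $t$ to the free source that minimizes
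\[ d(t,u)+\eta p_u, \]
breaking ties in favor of the source that arrived first. On a uniform metric with unit distances, this is \BO{} if later predicted arrivals get lower prices and the values $\eta p_u$ span less than $1$.

\subsubsection{Emulation}

Let $\cS$ be a lazy schedule that serves $L\ge1$ requests at cost $\Gamma$, starting from configuration $C$ and ending in $F$. An online algorithm with an advice tape \emph{emulates $\cS$ with ratio $c$} if it serves the same requests from $C$, moves to $F$ when told that the sequence has ended, and pays at most $c\Gamma$ in total. The algorithm knows nothing about $\cS$ except through the advice.

\subsection{Combining Online Algorithms}

Corollary~\ref{cor:robust} uses the combiner of Blum and Burch for metrical task systems, as \cite{Wei20} does for caching.

\begin{theorem}[\cite{BB00}, special case]\label{thm:bb}
Given two online $k$-server algorithms on a finite metric space of diameter $\Delta$, and $\gamma\in(0,1/4)$, there is a randomized online algorithm whose expected cost on every input is at most $1+\gamma$ times the smaller of their two costs, plus $O(k\Delta/\gamma)$.
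\end{theorem}

If the given algorithms are randomized, we apply this for each outcome of their coins.

\subsection{From Distances to Bits}

We need two encoding lemmas. The first is standard.

\begin{lemma}\label{lem:sets}
For $f\ge1$, every subset of $\{1,\ldots,N\}$ with at most $f$ elements has a self-delimiting description of $O(f\log(2+N/f))$ bits.
\end{lemma}

\begin{proof}
List the gaps between consecutive elements, starting from $0$. A gap $g$ has a prefix-free code of at most $2\log g+1$ bits, and one more bit announces whether another gap follows. By concavity, a set with $j\ge1$ elements takes at most $1+2j+2j\log(N/j)$ bits. The function $x\log(2+N/x)$ is increasing in $x$, which gives the bound.
\end{proof}

Our step size will be proportional to the average cost of a request. The algorithm does not know this real number, so we describe it relative to a distance that the algorithm has already seen.

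\begin{lemma}\label{lem:scale}
Let $\cS,L,\Gamma,C,F$ be as in Section~\ref{sec:setup}, let $\theta\in(0,1]$, and put $\eta_0=\theta\Gamma/L$. Call a request \emph{early} if it and all its predecessors are within distance $\eta_0$ of some point of $C$, and \emph{late} otherwise.
\begin{enumerate}
\item An excursion from $C$ to an early request costs at most $2\eta_0$.
\item Some lazy schedule $\cS'$ serves only the late requests, starts from $C$, has cost $\Gamma'$, and ends in a configuration $F'$ with $\Gamma'+\dist(F',F)\le\Gamma$.
\item An algorithm that is told which request is the first late one can, when that request arrives, compute a number $\eta\in(\eta_0/2,\eta_0]$ from at most $\log(L/\theta)+1$ further bits.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. For (2), shortcut the path of each server in $\cS$ past its early requests. A server that serves a late request ends where it did before, and its path gets no longer. Any other server stays at its initial position, from which its position in $F$ is no farther than the length of its old path.

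For (3), let $x$ be the distance from the first late request to the nearest point of $C$. Then $\eta_0<x\le\Gamma$, and in particular $\eta_0>0$. Let $a$ be the least integer with $2^{-a}x\le\eta_0$, so that $1\le a<\log(L/\theta)+1$. Send $a$ in unary and set $\eta=2^{-a}x$.
\end{proof}

\section{A First Analysis of \BP{}}\label{sec:first}

In this section, fix a matching instance with $L$ requests and $K$ sources, a solution $\mu^*$ of cost $\Gamma$, and a step size $\eta>0$. Let $U$ be the set of the $L$ sources that $\mu^*$ uses. We run \BP{} on the sources in $U$ only. Write $N(t)$ for the set of sources in $U$ that arrive before request $t$, and note that $N(1)\subseteq N(2)\subseteq\cdots$.

\begin{proposition}\label{prop:prices}
There are integer prices $(p_u)_{u\in U}$ under which \BP{} produces a solution $\mu$ satisfying
\begin{equation}\label{eq:cs}
d(t,\mu(t))+\eta p_{\mu(t)}\le d(t,u)+\eta(p_u+1)\qquad\text{for all $t$ and all $u\in N(t)$.}
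\end{equation}
\end{proposition}

\begin{proof}
We run an offline auction. Each $u\in U$ has a price $p_u$, initially $0$, and an owner $o(u)\in\{1,\ldots,L,\infty\}$, initially $\infty$ (unowned). The \emph{quote} of $u$ to request $t$ is
\[
q_t(u)=\begin{cases}p_u+1&\text{if }o(u)<t,\\ p_u&\text{otherwise.}\end{cases}
\]
Thus a request must outbid an earlier owner but need only match a later one. The \emph{favorite} of $t$ is the source $u\in N(t)$ that minimizes $d(t,u)+\eta q_t(u)$, with ties broken as in \BP{}. While some request $t$ owns nothing, it takes its favorite $u$: we set $p_u\leftarrow q_t(u)$ and then $o(u)\leftarrow t$.

\emph{Invariant.} Each step either lowers $o(u)$ and keeps $p_u$, or raises $p_u$ by one. In both cases no quote decreases. Moreover, as long as $t$ owns $u$, the quote $q_t(u)$ equals the quote that $t$ accepted. Hence every request that owns a source owns its current favorite.

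\emph{Termination.} Consider a step taken by a request $t_1$. For $i=1,2,\ldots$, let $u_i=\mu^*(t_i)$, and if $u_i$ is owned let $t_{i+1}=o(u_i)$. The requests $t_i$ are distinct, because $\mu^*$ is injective, no request owns two sources, and $t_1$ owns none. So the sequence reaches an unowned source $u_j$ with $j\le L$. This source has never been taken, so its price is $0$. For $i<j$, the invariant for $t_{i+1}$ gives
\[ \eta p_{u_i}\le d(t_{i+1},u_{i+1})+\eta(p_{u_{i+1}}+1). \]
Chaining these inequalities yields
\[ d(t_1,u_1)+\eta q_{t_1}(u_1)\le\sum_{i=1}^j d(t_i,u_i)+\eta j\le\Gamma+\eta L. \]
The favorite of $t_1$ is at least as good as $u_1$, so the quote that $t_1$ accepts is at most $\Gamma/\eta+L$. Prices are therefore bounded. Each source is taken at most $L$ times at each price, so the auction stops.

\emph{The online run.} At the end, each request $t$ owns a source $\mu(t)$, and $\mu$ is a bijection onto $U$. Inequality \eqref{eq:cs} follows from the invariant, since $q_t(u)\le p_u+1$. Suppose inductively that \BP{} agrees with $\mu$ before request $t$. Its free sources are then exactly the $u\in N(t)$ with $o(u)\ge t$, and for these $q_t(u)=p_u$. The source $\mu(t)$ is one of them and is the favorite of $t$, so \BP{} chooses it.
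\end{proof}

Fix these prices and this solution $\mu$ for the next two statements.

\begin{lemma}\label{lem:lipschitz}
The cost of $\mu$ is at most $\Gamma+\eta L$. Moreover, if $u,v\in U$ are both free when some request arrives, then
\[ |p_u-p_v|\le d(u,v)/\eta+1. \]
\end{lemma}

\begin{proof}
Sum \eqref{eq:cs} over all $t$ with $u=\mu^*(t)$. Both $\mu$ and $\mu^*$ are bijections onto $U$, so the prices cancel and the first claim follows.

Now let $u$ and $v$ be free when request $t$ arrives, and let $t'=\mu^{-1}(u)$. Then $t'\ge t$, so $v\in N(t')$. By \eqref{eq:cs} and the triangle inequality,
\[ \eta(p_u-p_v)\le d(t',v)-d(t',u)+\eta\le d(u,v)+\eta. \]
Exchanging $u$ and $v$ completes the proof.
\end{proof}

The prices may be large, but Lemma~\ref{lem:lipschitz} lets us drop their high-order bits.

\begin{proposition}\label{prop:code}
Let $\lambda\ge1$ be a power of two. An online algorithm that knows $\eta$ and $\lambda$ can produce $\mu$ while reading at most
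\[ K+L(\log\lambda+8)+\frac{3\Gamma}{\lambda\eta} \]
bits of advice.
\end{proposition}

\begin{proof}
The \emph{level} of request $t$, and also of the source $\mu(t)$, is the least integer $m_t\ge0$ with $d(t,\mu(t))\le2^{m_t}\lambda\eta$. If $m_t\ge1$, then $d(t,\mu(t))>2^{m_t-1}\lambda\eta\ge m_t\lambda\eta$. Lemma~\ref{lem:lipschitz} therefore gives
\[ \sum_t m_t\le\frac{\Gamma+\eta L}{\lambda\eta}\le\frac{\Gamma}{\lambda\eta}+L. \]

The advice is read as follows.
\begin{itemize}
\item When a source $u$ arrives, one bit says whether $u\in U$. If so, the algorithm reads its level $m$ in unary ($m+1$ bits) and the residue of $p_u$ modulo $2^{m+3}\lambda$ ($m+3+\log\lambda$ bits).
\item When a request arrives, the algorithm reads its level $m$ in unary ($m+1$ bits).
\end{itemize}
The total is $K+\sum_t(3m_t+5+\log\lambda)$, which is within the stated bound.

Suppose that the algorithm has agreed with $\mu$ so far and that request $t$ has level $m$. Its \emph{candidates} are the free sources in $U$ that have level $m$ and lie within distance $2^m\lambda\eta$ of the request. The source $\mu(t)$ is a candidate. Any two candidates are within distance $2^{m+1}\lambda\eta$ of each other, so by Lemma~\ref{lem:lipschitz} their prices differ by at most
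\[ 2^{m+1}\lambda+1<2^{m+2}\lambda. \]
This is less than half the modulus, so the residues determine the exact difference of the prices. The algorithm can thus apply the rule of \BP{} to the candidates. That rule prefers $\mu(t)$ to every other free source in $U$, so it selects $\mu(t)$.
\end{proof}

We now return to the $k$-server problem.

\begin{proposition}\label{prop:dense}
For $\eps\in(0,1]$, there is an online algorithm that emulates every lazy schedule with ratio $1+\eps$. For $k$ servers and $L$ requests it reads at most
\[ (L+1)\log(1/\eps)+26L+2k \]
bits of advice.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:scale} with $\theta=\eps/2$, and let $\lambda$ be the power of two in $[1/\eps,2/\eps)$. The algorithm has three stages.
\begin{enumerate}
\item It reads one bit per request until the first late request is announced, and serves the early requests by excursions. When the first late request arrives, it learns $\eta$. This takes at most $L+\log(2L/\eps)+1\le3L+\log(1/\eps)$ bits.
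\item It serves the late requests by Proposition~\ref{prop:code}, with the schedule $\cS'$ in the role of $\mu^*$. There are at most $L+k$ sources, and $\lambda\eta>\Gamma/(4L)$. So this takes at most $(L+k)+L(\log(1/\eps)+9)+12L$ bits. The same sources are used as in $\cS'$, so the algorithm ends this stage in $F'$.
\item It reads $L+k$ bits that mark the sources left unused by $\cS$, and moves from $F'$ to $F$.
\end{enumerate}
If there is no late request, the second stage is empty and $F'=C$. The bit counts add up to the stated bound. Each early request costs at most $2\eta_0$. By Lemma~\ref{lem:lipschitz}, the late requests cost at most $\Gamma'$ plus $\eta\le\eta_0$ each. The total cost is therefore at most
\[ \Gamma'+\dist(F',F)+2\eta_0L\le(1+\eps)\Gamma.\qedhere \]
\end{proof}

\begin{remark*}
The auction takes at most $L^2(\Gamma/\eta+L+1)$ steps. Given the schedule $\cS$, the advice in Proposition~\ref{prop:dense} can therefore be computed in time polynomial in $L$, $k$, and $1/\eps$.
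\end{remark*}

\section{A More Economical Use of Advice}\label{sec:second}

To get below one bit per request, we run \BP{} on only a few requests. Each of them sets up a \emph{station}, where a server waits while nearby requests are served by excursions. The difficulty is to tell the algorithm which station is no longer needed without naming it. We do so by keeping the stations far apart.

\begin{proposition}\label{prop:sparse}
For every integer $H\ge2$, there is an online algorithm that emulates every lazy schedule with ratio $31H$. For $k$ servers and $L$ requests it reads $O((L/H+k)\log H)$ bits of advice.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:scale} with $\theta=1$. The early requests are served by excursions, at total cost at most $2\Gamma$. If there are late requests, the algorithm learns $\eta$ and sets $D=H\eta$, so that
\[ \frac{H\Gamma}{2L}<D\le\frac{H\Gamma}{L}. \]
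Put $f=L/H+k$.

\emph{Chunks.} For each server of $\cS'$, cut its list of requests into consecutive \emph{chunks} of $H$ requests, allowing the last chunk to be shorter. There are at most $f$ chunks. Let $\ell_c$ be the sum of the distances between consecutive requests of chunk $c$, so that $\sum_c\ell_c\le\Gamma$. The \emph{rank} $j_c$ is the least integer $j\ge0$ with $\ell_c\le2^jD$, and the \emph{radius} is $R_c=2^{j_c}D$. Then
\[ j_c\le\ell_c/D\qquad\text{and}\qquad R_c\le D+2\ell_c. \]

\emph{Stations.} The oracle scans the late requests in order. Suppose that the current request belongs to chunk $c$. If $c$ has not yet opened a station, and no open station of rank $j_c$ is within distance $2R_c$ of the request, then $c$ opens a station of rank $j_c$ at the request. After the last request of $c$, its station closes, if it has one. This construction has three properties.
\begin{enumerate}
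\item Two open stations of the same rank $j$ are more than $2^{j+1}D$ apart. This holds by the opening rule.
\item Each request of $c$ is within distance $2R_c$ of an open station. Indeed, either $c$ has a station, which is within distance $\ell_c\le R_c$, or a nearby station has just prevented it from opening one.
\item When the station of $c$ closes, it is the only open station of rank $j_c$ within distance $R_c$ of the current request. A second one would violate (1).
\end{enumerate}
The advice gives the set of opening times and the set of closing times. It also gives the rank of each station in unary, once when it opens and once when it closes. By (3), the algorithm always knows which stations are open.

\emph{Supplying the stations.} Form a matching instance as follows. The points of $C$ arrive first as sources. Each station arrives as a request when it opens, and as a source when it closes. Assign each station to the previous station of the same server of $\cS'$, or to that server's initial position if there is none. The chunks of one server do not overlap in time, so this is a solution. By the triangle inequality it costs at most $\Gamma$.

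The algorithm runs Proposition~\ref{prop:code} on this instance, with step size $D$ and $\lambda=1$. When a station opens, it moves the server from the chosen source to the station, and keeps it stationed there until the station closes. Every other late request is served by an excursion.

\emph{Cost.} By Lemma~\ref{lem:lipschitz}, supplying the stations costs at most $\Gamma+DL\le(H+1)\Gamma$. By (2), an excursion for a request of chunk $c$ costs at most $4R_c\le4D+8\ell_c$. These excursions cost at most $4DL+8H\Gamma\le12H\Gamma$ in total. Including the early requests, the cost so far is at most $(13H+3)\Gamma\le15H\Gamma$. Finally, the algorithm is told the $k$ sources that $\cS$ leaves unused, and moves to $F$. Going by way of $C$, this costs at most $15H\Gamma+\Gamma$. The total is at most $31H\Gamma$.

\emph{Advice.} We send four sets: the first late request, the opening times, the closing times, and the sources unused by $\cS$. Each has at most $f$ elements, from a range of size at most $L+k\le Hf$. By Lemma~\ref{lem:sets} they take $O(f\log H)$ bits. The number $\eta$ takes at most $\log L+1=O(f+\log H)$ bits. Since $\Gamma/D\le2L/H\le2f$, the ranks take at most $2f+2\Gamma/D=O(f)$ bits. Proposition~\ref{prop:code} takes at most $(f+k)+8f+3\Gamma/D=O(f)$ bits.
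\end{proof}

\section{Proofs of Upper Bounds}

We can now derive the upper bounds stated in Section~\ref{sec:intro}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\eps<1/k$, name the server that an optimal lazy schedule uses for each request. This takes $n\lceil\log k\rceil$ bits. Otherwise, emulate an optimal lazy schedule by Proposition~\ref{prop:dense}, omitting the final move. The extra term $\log(1/\eps)\le\log k$ is absorbed in $O(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Emulate an optimal lazy schedule by Proposition~\ref{prop:sparse}, omitting the final move.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:request}]
The algorithm first gathers all servers at one initial position $z$, at some cost $B$ that depends only on the initial configuration. Let $\OPT'\le\OPT+B$ be the optimal cost when all servers start at $z$.

Let \emph{block $q$} consist of the requests $t$ with $2^q\le t<2^{q+1}$. We will choose a lazy schedule $\cS$ that, through the end of block $q$, uses only its first $k_q$ servers, where $k_q$ is nondecreasing in $q$. In each block we emulate $\cS$ with these $k_q$ servers. Each emulation ends in the configuration of $\cS$, so the next one starts from the right place. The oracle concatenates the advice strings of the blocks and sends the result at $b$ bits per request. It suffices that, for each $q$, the strings through block $q$ have total length at most $b2^q$. They have then all arrived by the first request of block $q$.

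\emph{Case $b\ge60$.} Let $\eps=2^{-(b-60)/4}$. Let $\cS$ be an optimal lazy schedule from $z$, with its servers numbered in order of first use, and take $k_q=\min\{k,2^{q+1}\}$. By Proposition~\ref{prop:dense}, block $q$ needs at most $2^q(2\log(1/\eps)+30)$ bits. Blocks $0,\ldots,q$ together need at most $2^q(4\log(1/\eps)+60)=b2^q$ bits. The cost is at most $B+(1+\eps)\OPT'$.

\emph{Case $b<60$.} It is enough to get a constant ratio with $b=1$. Let $H$ be a large constant power of two, and modify an optimal lazy schedule from $z$ as follows. A server \emph{departs} when it serves its $(H+1)$-st request. Until then it stays at $z$, and each of its first $H$ requests is served by a round trip from $z$. Such a trip costs at most twice the length of that server's whole path, so the modified schedule costs at most $(2H+1)\OPT'$.

Number the servers in order of departure, with those that never depart last. Let each round trip be made by the lowest-numbered server that has not yet departed. At most $t/H$ servers depart by time $t$, so only the first $\lfloor t/H\rfloor+1$ servers have been used by then.

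The first $H-1$ requests are all served by round trips, which our algorithm copies without advice. Let $\cS$ be the lazy version of the rest of the schedule. For each block with $2^q\ge H$ we may take $k_q\le3\cdot2^q/H$. By Proposition~\ref{prop:sparse}, the blocks through $q$ need $O(2^q(\log H)/H)$ bits, which is at most $2^q$ once $H$ is large enough. The cost is at most $B+31H(2H+1)\OPT'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:robust}]
Take the algorithm of Corollary~\ref{cor:request} with $b=O(\log(1/\eps))$ large enough for ratio $1+\eps/3$. Extend it to arbitrary bits: if it ever runs out of advice or cannot carry out a step, it serves all remaining requests by excursions. Combine it with the $\rho$-competitive algorithm by Theorem~\ref{thm:bb}, with $\gamma=\eps/3$. Both guarantees follow, since $(1+\eps/3)^2\le1+\eps$.
\end{proof}

\section{A Matching Lower Bound}

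The hard input is a long series of rounds, each of which hides a permutation. An algorithm that makes few mistakes must know almost everything about these permutations in advance.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $h=\min\{k,\lfloor1/\eps\rfloor\}$ and $[h]=\{1,\ldots,h\}$.

\emph{The space.} Layer $0$ consists of the $k$ initial positions, with \emph{indices} $1,\ldots,k$. For $a\ge1$, layer $a$ has a point $(a,S)$ for each nonempty $S\subseteq[h]$, and this point has index $h+1-|S|$. The point $(a,S)$ is at distance $1$ from each point of layer $a-1$ whose index lies in $S$. All other pairs of distinct points are at distance $2$. This is a metric, since every nonzero distance is $1$ or $2$.

\emph{The inputs.} An input is given by permutations $\pi_1,\ldots,\pi_R$ of $[h]$ and has $n=Rh$ requests. For $t=1,\ldots,h$, the $t$-th request of round $a$ is the point $(a,S_t)$, where
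\[ S_t=\{\pi_a(t),\ldots,\pi_a(h)\}. \]
This point has index $t$. It can be served at cost $1$ from the point of index $\pi_a(t)$ requested in the previous round, or from the initial position with that index if $a=1$. Hence $\OPT\le n$.

We may assume that the algorithm is lazy. Every request is at a new point, so it costs $1$ or $2$, and no point ever holds two servers. Let $e_a$ be the number of requests of cost $2$ in round $a$. Then $\ALG=n+\sum_ae_a$. If the algorithm is $(1+\eps)$-competitive with additive term $\beta$, then for all $R\ge\beta$ and all inputs,
\begin{equation}\label{eq:errors}
\sum_ae_a\le\eps hR+\beta\le2R.
\end{equation}

\emph{Counting within a round.} Fix the advice, the permutations $\pi_1,\ldots,\pi_{a-1}$, and an integer $e\ge0$. We claim that at most $2^hh^e(e+1)^h$ choices of $\pi_a$ give $e_a=e$.

Call $i\in[h]$ \emph{occupied} if a server is on the point of layer $a-1$ with index $i$ that was requested in the previous round (or is an initial position). During round $a$, an unoccupied index never becomes occupied. The $t$-th request can cost $1$ only by using, and so vacating, an occupied index in $S_t$. Suppose that $e_a=e$, and consider the moment just after the $t$-th request is served.
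\begin{itemize}
\item At least $h-t-e$ of the remaining requests cost $1$. They use distinct indices of $S_t\setminus\{\pi_a(t)\}$, all of which are occupied now. So $S_t$ has at most $e+1$ unoccupied indices.
\item Call $t$ \emph{wasteful} if $\pi_a(t)$ is still occupied. This index has not been used so far, and it lies in no later set $S_{t'}$. So it is not among the $h-e$ distinct indices used at cost $1$ in this round. Hence at most $e$ steps are wasteful.
\end{itemize}
The values $\pi_a(1),\ldots,\pi_a(t-1)$ determine the first $t$ requests of the round, and so they determine the occupied indices at this moment. Thus $\pi_a$ is determined by three pieces of data: the set of wasteful steps, the value $\pi_a(t)$ at each wasteful step, and the position of $\pi_a(t)$ among the unoccupied indices of $S_t$ at each other step. This proves the claim.

\emph{Counting inputs.} Since $h\le2^h$ and $e+1\le2^e$, the bound in the claim is at most $2^{h+2he}$. Fix the advice and a vector $(e_1,\ldots,e_R)$ satisfying \eqref{eq:errors}. At most $2^{hR+4hR}=2^{5n}$ inputs give this vector. There are $\binom{3R}{R}\le2^{3n}$ such vectors, so one advice string is good for at most $2^{8n}$ inputs.

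The number of inputs is $(h!)^R\ge(h/3)^n$. If the algorithm reads at most $Q$ bits on each of them, then $2^Q\cdot2^{8n}\ge(h/3)^n$. Since $h\ge\frac12\min\{k,1/\eps\}$, we conclude that
\[ Q\ge n(\log h-10)\ge n\bigl(\log\min\{k,1/\eps\}-11\bigr).\qedhere \]
\end{proof}

\end{document}
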